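\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Br}{Br}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\n}{\mathfrak n}

\title{Congruences of elliptic curves and the $abc$ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a number field $K$ satisfying the $abc$ conjecture, we prove the Frey--Mazur conjecture over $K$: for $N$ large in terms of $K$, two elliptic curves with isomorphic $N$-torsion are isogenous. Under the same hypothesis we answer Serre's uniformity question over $K$ and bound the degrees of cyclic isogenies between curves without complex multiplication. We end with consequences for modular diagonal quotient surfaces and for Brauer groups of Kummer surfaces.
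\end{abstract}

\maketitle

\section{Introduction}

Two elliptic curves $E$ and $E'$ over a number field $K$ are called \emph{$N$-congruent} if there is an isomorphism
\[\psi:E[N]\longrightarrow E'[N]\]
commuting with $G_K=\mathrm{Gal}(\bar K/K)$. A $K$-isogeny of degree prime to $N$ gives such a congruence. Once we fix the power $\varepsilon$ to which $\psi$ raises the Weil pairing, the triples $(E,E',\psi)$ are parametrised by a quotient $Z_{N,\varepsilon}$ of $X(N)\times X(N)$. Kani and Schanz \cite{KS} showed that this surface is of general type for $N\geq 13$.

In \cite{Ma2}, Mazur asked whether congruences of large level always come from isogenies. Over $\Q$, Kraus and Oesterl\'e \cite{KO} found non-isogenous $7$-congruent curves, and examples are now known for all primes up to $17$ (see \cite{CF}). The Frey--Mazur conjecture predicts that the levels of such examples are bounded; see Darmon \cite{Da} for its different forms. Bakker and Tsimerman \cite{BT} proved the analogue for prime levels over function fields of complex curves.

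Serre \cite{Se1} proved that, if $E$ has no complex multiplication, the representation $\rho_{E,p}:G_K\to\GL_2(\F_p)$ is surjective for large $p$. He asked for a bound independent of $E$. Over $\Q$, the work of Mazur \cite{Ma2} and of Bilu and Parent \cite{BP} reduces the question to normalisers of non-split Cartan subgroups. Larson and Vaintrob \cite{LV} bounded the prime degrees of isogenies under the generalised Riemann hypothesis, for fields containing no Hilbert class field of an imaginary quadratic field.

Recently a proof of the $abc$ conjecture over number fields was announced by OpenAI; it is used by Bhargava and Burungale in \cite{BB}. Now $abc$ is an inequality on a curve. One may ask whether it is strong enough to control the surfaces $Z_{N,\varepsilon}$, and all the levels at once. We show that it is.

\begin{theorem}\label{T1}
Let $K$ be a number field satisfying the $abc$ conjecture. There is a constant $B(K)$ such that two elliptic curves over $K$ which are $N$-congruent for some integer $N>B(K)$ are isogenous over $K$.
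\end{theorem}

\begin{theorem}\label{T2}
Let $K$ be a number field satisfying the $abc$ conjecture. There is a constant $B(K)$ such that, for every elliptic curve $E$ over $K$ without complex multiplication over $\bar K$,
\begin{enumerate}
\item every cyclic $K$-isogeny from $E$ has degree at most $B(K)$;
\item $\rho_{E,p}$ is surjective for every prime $p>B(K)$.
\end{enumerate}
\end{theorem}

We have not examined the announced proof of $abc$, so we keep it as a hypothesis. Granting that proof, both theorems hold for every number field. They use only the weak height inequality (H) of section 2, for which $abc$ with one exponent smaller than $6/5$ is enough. The constants are ineffective.

The main idea is to exchange the varying level $N$ for the powers of a fixed prime $\ell$. Gluing $E$ and $E'$ along $\psi$ gives an abelian surface $A$ containing $E$. Whatever $N$ is, the maps $E[\ell^r]\to A[\ell^r]$ then give rational points on one fixed tower of covers of a moduli space.

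Several ingredients have earlier models. The gluing is that of Frey and Kani \cite{FK}, and Masser and W\"ustholz \cite{MW1} used such quotients to bound Galois images in terms of the height. Lemma \ref{cover} extends to higher dimension a step in Elkies's deduction of Mordell's conjecture from $abc$ \cite{El}. The comparison of a ramification locus with the volume is central in \cite{BT} and, for full level structures under Vojta's conjecture, in \cite{AV}. Fixed points of inertia in $\ell$-adic towers of curves were studied by Cadoret and Tamagawa \cite{CT}.

We shall use several times the isogeny estimate of Masser and W\"ustholz (\cite{MW2}, Theorem II; see also \cite{GR}). If $A_0$ and $A$ are $K$-isogenous abelian varieties, there is a $K$-isogeny $f:A_0\to A$ with
\begin{equation}\label{MW}
\deg f\leq C\max(1,h_F(A_0))^{\gamma}.
\end{equation}
Here $h_F$ is the stable Faltings height, and $C,\gamma$ depend only on $\dim A_0$ and $[K:\Q]$.

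Section 2 collects facts about heights and derives (H). In section 3 we bound the primes at which a rational point of a ramified cover can meet the boundary. Section 4 combines this bound with monodromy to obtain a uniform result on elliptic factors of abelian varieties. Theorem \ref{T1} is deduced in section 5 and Theorem \ref{T2} in section 6. The last section returns to the surfaces $Z_{N,\varepsilon}$ and treats Kummer surfaces.

\section{Heights and bad reduction}

We refer to \cite{BG} for heights and record only the properties needed later. We fix an embedding $\bar K\subset\C$.

\subsection{Heights and orders of contact}

Heights are absolute and logarithmic. On a quasi-projective variety, $h$ denotes the height for a fixed projective embedding. For any morphism $f$ of such varieties we have $h(f(w))\ll h(w)+1$. In particular the heights given by two embeddings are comparable.

A finite place $v$ of $K$ is identified with its valuation $K^*\to\Z$. If $k_v$ is the residue field and $T$ is a finite set of places, put
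\[\lambda_v=\frac{\log\#k_v}{[K:\Q]},\qquad \lambda(T)=\sum_{v\in T}\lambda_v .\]
If $v$ is unramified in a finite extension, the weights of the places above $v$ add up to $\lambda_v$.

Let $D$ be an effective Cartier divisor on a projective variety $W$. Choose a model of $(W,D)$ over a ring of $S$-integers. For $v\notin S$ and $w\in W(K)\setminus D$, the \emph{order of contact} $(w\cdot D)_v$ is the valuation at $w$ of a local equation of $D$. We have
\begin{equation}\label{contact}
\sum_{v\notin S}(w\cdot D)_v\,\lambda_v\leq h_D(w)+O(1).
\end{equation}
In particular $h_D$ is bounded below outside $D$. We enlarge $S$ without comment when a new model is introduced. This changes the weight of any set of places under consideration by $O(1)$.

\subsection{The height inequality}

The $abc$ conjecture over $K$ states that, for each $\epsilon>0$,
\[h(x)\leq(1+\epsilon)\,\lambda\big(\{v:\ v(x)\neq0\text{ or }v(x-1)\neq 0\}\big)+O_{K,\epsilon}(1)\]
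for all $x\in K\setminus\{0,1\}$.

For $j\in K\setminus\{0,1728\}$, let $\Sigma(j)$ be the set of places $v\nmid 6$ satisfying one of the conditions
\begin{equation}\label{Sigma}
v(j)<0;\qquad v(j)>0\text{ and }3\nmid v(j);\qquad v(j-1728)\text{ is positive and odd}.
\end{equation}
Put $m(j)=\lambda(\Sigma(j))$. The next lemma is a form of Frey's height conjecture \cite{Fr}, and its deduction from $abc$ is classical.

\begin{lemma}\label{abc}
If $K$ satisfies the $abc$ conjecture, then $h(j)\leq 14\,m(j)+O_K(1)$.
\end{lemma}

\begin{proof}
Apply $abc$ to $x=j/1728$ with $\epsilon=1/10$, and consider the places $v\nmid6$ outside $\Sigma(j)$. Those with $v(j)>0$ have $v(j)\geq3$, so their total weight is at most $h(j)/3$. Those with $v(j-1728)>0$ have total weight at most $h(j)/2+O(1)$. Hence
\[h(j)\leq \tfrac{11}{10}\left(\tfrac56h(j)+m(j)\right)+O_K(1).\qedhere\]
\end{proof}

Until the end of section 6 we assume only that
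\begin{equation}
h(j)\ll_K m(j)+1\qquad\text{for all }j\in K\setminus\{0,1728\}.\tag{H}
\end{equation}

\subsection{A parameter space}

For an abelian variety $A$ over $K$, let $\n(A)$ be the total weight of its places of bad reduction. We use the following standard facts \cite{Fa}, \cite{Ra}, \cite{Za}.
\begin{itemize}
\item An elliptic curve satisfies $h_F(E)\leq h(j(E))/12+O(1)$.
\item An isogeny $f:A_0\to A$ gives $h_F(A)\leq h_F(A_0)+\frac12\log\deg f$.
\item The variety $(A\times A^\vee)^4$ has a principal polarisation over $K$. It has height $8h_F(A)$ and the same bad places as $A$.
\item The moduli point of a principally polarised $A$ with level $3$ structure has height $\ll\max(1,h_F(A))$.
\item There are finitely many $A$ over $K$ of given dimension with $\n(A)$ bounded.
\end{itemize}

\begin{lemma}\label{param}
Let $g\geq1$. There is a quasi-projective $K$-scheme $U_g$, carrying an elliptic curve $\cE$ and a principally polarised abelian scheme $\cA$ of relative dimension $g$, with the following property. Every pair $(E,A)$ of this type over $K$ is $K$-isomorphic to the fibre at a point $w\in U_g(K)$ such that
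\[h(w)\ll h(j(E))+\max(1,h_F(A))+\n(E\times A).\]
\end{lemma}

\begin{proof}
Let $Y$ be the fine moduli scheme of pairs $(E,A)$ with bases of $E[3]$ and $A[3]$. The group $Q=\GL_2(\F_3)\times\GL_{2g}(\F_3)$ acts on $Y$ and on the universal families. It acts freely, by permutations, on the open set $\Omega\subset\mathbb A^{Q}$ of points with distinct coordinates. The families therefore descend to $U_g=(Y\times\Omega)/Q$.

Given $(E,A)$, the bases of $E[3]$ and $A[3]$ form a $Q$-torsor $\operatorname{Spec}R$ over $K$, with an equivariant map to $Y$. If $\theta\in R$ separates the geometric points, then $x\mapsto(\theta(qx))_{q\in Q}$ is an equivariant map to $\Omega$. Passing to the quotient gives $w\in U_g(K)$ with fibre $(E,A)$. The coordinates in $Y$ have the required height, so it remains to choose $\theta$.

The \'etale algebra $R$ has bounded degree and is unramified over $K$ outside $3$ and the bad places of $E\times A$. Its absolute discriminant thus satisfies $\log|d_R|\ll\n(E\times A)+1$ (\cite{Se2}, \S1). By Minkowski's second theorem, $R$ has a $\Q$-basis of integral elements whose conjugates are all $\ll|d_R|^{1/2}$. Some combination of these elements with bounded integer coefficients separates the complex embeddings of $R$. We take it for $\theta$.
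\end{proof}

\section{Rational points on ramified covers}

In this section $U$ is a smooth, geometrically irreducible, quasi-projective $K$-variety of dimension $d\geq1$. A \emph{good compactification} is a smooth projective $W\supset U$ whose boundary $D=\sum D_a$ has normal crossings, with smooth and geometrically irreducible components. One exists after a finite extension of $K$.

Fix a component $D_0$ and an integer $e\geq1$. For $w\in U(K)$ put
\[T(w)=\{v\notin S:\ (w\cdot D_0)_v=e\ \text{ and }\ (w\cdot D_a)_v=0\text{ for }a\neq0\}.\]
We denote by $u\in\pi_1(U(\C))$ a small loop around $D_0$.

\subsection{Choice of a boundary divisor}

\begin{lemma}\label{select}
Let $j:U\to\PP^1\setminus\{0,1728,\infty\}$ be a morphism and let $\kappa>0$. Let $(w_i)$ be a sequence in $U(K)$ such that
\[h(w_i)\to\infty,\qquad m(j(w_i))\geq\kappa\,h(w_i).\]
After passing to a subsequence and to a finite extension of $K$, there are a good compactification $W$, a very ample divisor $L$, a component $D_0$, an integer $e\geq1$ and a real $\eta>0$ such that
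\begin{enumerate}
\item $\lambda(T(w_i))\geq2\eta\,h_L(w_i)$ for all $i$;
\item for any elliptic curve over $U$ with invariant $j$, the monodromy of $u^e$ on $H_1$ is different from $\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
When we extend $K$, we discard the ramified places and replace each other place by those above it. This preserves valuations and changes weights by $O(1)$.

Start with any good compactification. The functions $j$ and $j-1728$ are units on $U$. For $f$ equal to either of them and $v\notin S$, we thus have
\begin{equation}\label{val}
v(f(w))=\sum_a\ord_{D_a}(f)\,(w\cdot D_a)_v .
\end{equation}
So $(w_i\cdot D)_v\geq1$ for $v\in\Sigma(j(w_i))\setminus S$. By \eqref{contact}, the places with $(w_i\cdot D)_v>V$ have total weight $\ll h(w_i)/V$. For a large fixed $V$ we therefore obtain sets
\[T_i\subset\Sigma(j(w_i)),\qquad\lambda(T_i)\gg h(w_i),\]
on which $1\leq(w_i\cdot D)_v\leq V$. Only finitely many vectors $(e_a)=((w_i\cdot D_a)_v)$ can occur. Passing to a subsequence and shrinking $T_i$, we may suppose that this vector is the same for all $i$ and all $v\in T_i$, while keeping $\lambda(T_i)\gg h(w_i)$.

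Suppose two entries $e_a\geq e_b$ are positive, and blow up $D_a\cap D_b$. The orders of contact with the strict transforms of $D_a$, $D_b$ and with the exceptional divisor are $e_a-e_b$, $0$ and $e_b$. The others do not change. So the total order of contact decreases and remains positive. We repeat the selection on the new compactification. After fewer than $V$ blow-ups only one entry is positive, say $e_0=e$. Then $T_i\subset T(w_i)$, which gives (1).

For (2), put $r=e\ord_{D_0}(j)$ and $r'=e\ord_{D_0}(j-1728)$. By \eqref{val} and \eqref{Sigma}, either $r<0$, or $r$ is positive and prime to $3$, or $r'$ is positive and odd. Pull the elliptic curve back to a small disc meeting $D_0$ with multiplicity $e$ at a general point. On this disc $j$ and $j-1728$ have orders $r$ and $r'$. In Kodaira's classification the monodromy is $\pm1$ only for the types $I_0$ and $I_0^*$. These require $r\geq0$, $3\mid r$ and $2\mid r'$.
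\end{proof}

\begin{remark}\label{list}
Suppose $U$ and $j$ are defined over $\Q$. The field $K$ then affects only the terms $O(1)$ in this proof, and these are negligible because $h(w_i)\to\infty$. Hence $(W,L,D_0,e,\eta)$ can be taken in a finite list depending only on $U$, $j$ and $\kappa$.
\end{remark}

\subsection{Covers on which inertia has few fixed points}

\begin{lemma}\label{cover}
Fix $W,L,D_0,e$ as above and $\eta>0$. There is $\delta>0$, independent of the ground field, with the following property. Let $\pi:U'\to U$ be a geometrically connected finite \'etale cover of degree $\nu$, defined over $K$. Suppose $u^e$ fixes fewer than $\delta\nu$ points of a fibre. Then, for all $w'\in U'(K)$ outside a proper closed subset, the point $w=\pi(w')$ satisfies
\[\lambda(T(w))\leq\eta\,h_L(w)+O(1).\]
The closed subset and the term $O(1)$ may depend on the cover.
\end{lemma}

\begin{proof}
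Let $\pi:W'\to W$ be the normalisation of $W$ in $U'$. In local analytic coordinates adapted to $D$, each branch of $W'$ is a quotient of a polydisc obtained by extracting roots of the coordinates. In that polydisc the inverse image of $D_0$ is irreducible. So $\pi^{-1}(D_0)$ is locally irreducible, and its irreducible components are pairwise disjoint.

Let $D'$ be the part of $\pi^*D_0$ supported on the components whose ramification index divides $e$. It is open and closed in $\pi^*D_0$. It is therefore an effective Cartier divisor, defined over $K$, and
\[\mathcal O(D')|_{D'}\simeq\pi^*\mathcal O(D_0)|_{D'}.\]
The ramification indices are the lengths of the cycles of $u$. Hence the generic degree $\nu_0$ of $D'\to D_0$ is the number of fixed points of $u^e$.

\emph{An auxiliary section.} Choose integers $a\geq1/\eta$ and $b\geq1$ such that $bL+D_0$ is very ample. As $k\to\infty$,
\[h^0(W',k\pi^*L)=\nu\,L^d\,\frac{k^d}{d!}+O(k^{d-1}).\]
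The subspace $H^0(W',k\pi^*L-akD')$ has codimension at most
\[\sum_{s=0}^{ak-1}h^0\big(D',\pi^*(kL-sD_0)\big).\]
Since $W'$ is normal, $D'$ has no embedded points. Multiplication by a general section of $bL+D_0$, or of $L$, is thus injective on $D'$. Each term of the sum is then at most
\[h^0\big(D',(1+ab)k\,\pi^*L\big)=\nu_0\,(L^{d-1}\cdot D_0)\,\frac{(1+ab)^{d-1}k^{d-1}}{(d-1)!}+o(k^{d-1}).\]
Put
\[\delta=\frac{L^d}{d\,a\,(1+ab)^{d-1}\,(L^{d-1}\cdot D_0)} .\]
If $\nu_0<\delta\nu$, the subspace is nonzero for some $k$. So $k\pi^*L\sim akD'+R$ with $R$ effective. By \eqref{contact}, for $w'\in U'(K)\setminus R$ we get
\begin{equation}\label{liou}
a\sum_{v\notin S}(w'\cdot D')_v\,\lambda_v\leq h_L(w)+O(1).
\end{equation}

\emph{The places of $T(w)$.} Let $W^\circ$ be the complement in $W$ of the boundary components other than $D_0$. Over $W^\circ$ the variety $W'$ is smooth and $\pi^*D_0=\sum_s sD^{(s)}$, where $D^{(s)}$ is the reduced union of the components of index $s$. The $D^{(s)}$ are disjoint Cartier divisors there, and this description extends to the models.

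Let $v\in T(w)$. Then $w'$ is a $v$-integral point of $\pi^{-1}(W^\circ)$. It meets exactly one $D^{(s)}$, and $s\,(w'\cdot D^{(s)})_v=e$. Thus $s$ divides $e$, and $(w'\cdot D')_v=e\geq1$. The lemma follows from \eqref{liou}.
\end{proof}

\section{Monodromy and elliptic factors}

\subsection{Background}

Let $U$ be as in section 3. Let $\cE\to U$ be an elliptic curve with non-constant invariant and $\cA\to U$ a principally polarised abelian scheme. At a base point of $U(\C)$, put
\[H=H_1(\cE,\Z),\qquad H'=H_1(\cA,\Z),\qquad\Lambda=\Hom(H,H').\]
Let $\Gamma\subset\GL(H)\times\GL(H')$ be the monodromy group, $\mathbf G$ its Zariski closure over $\Q$, and $\mathfrak g$ the Lie algebra of $\mathbf G$. We use two results of Deligne (\cite{De}, 4.2.6--4.2.9).
\begin{itemize}
\item The Lie algebra $\mathfrak g$ is semisimple.
\item The local system $\Lambda_\Q$ is semisimple, and its isotypic components are subvariations of Hodge structure.
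\end{itemize}

The image of $\Gamma$ in $\SL(H)$ has finite index, because the invariant of $\cE$ is not constant. So $\mathfrak g\to\mathfrak{sl}(H_\Q)$ is onto. If $\mathfrak g'$ is its kernel, we have a decomposition into ideals
\[\mathfrak g=\mathfrak s\oplus\mathfrak g',\qquad\mathfrak s\simeq\mathfrak{sl}(H_\Q),\]
which is preserved by $\mathbf G$.

Fix a prime $\ell$. The closure $G$ of $\Gamma$ in $\GL(H\otimes\Z_\ell)\times\GL(H'\otimes\Z_\ell)$ is a compact $\ell$-adic Lie group. We give it the Haar measure of mass $1$.

\begin{lemma}\label{mono}
Let $t\in\Gamma$ act on $H$ by a matrix other than $\pm1$, and let $\varphi\in\Lambda\otimes\Z_\ell$ be nonzero. Suppose that
\[Z=\{g\in G:\ tg\varphi=g\varphi\}\]
has positive measure. Then there is an integer $c_0\geq1$ such that, for every $w\in U(\C)$, there is a homomorphism $\alpha:\cE_w\to\cA_w$ with $\alpha^\vee\alpha=c_0$.
\end{lemma}

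Here both varieties are identified with their duals by the polarisations.

\begin{proof}
The set $Z$ is defined by analytic equations, and the zeros of a nonzero convergent power series form a null set. Hence $Z$ contains a coset $g_0G_0$ of an open subgroup. Put $t_0=g_0^{-1}tg_0$, and let $Y\neq0$ be the $\Q_\ell$-span of $G_0\varphi$. Then $t_0$ acts trivially on $Y$. Moreover $Y$ is stable under $\Gamma\cap G_0$, which has finite index in $\Gamma$. So $Y$ is a module over $\mathfrak g_\ell=\mathfrak g\otimes\Q_\ell$.

Let $\mathfrak k\subset\mathfrak g_\ell$ be the ideal annihilating $Y$. For $\xi\in\mathfrak g_\ell$ and $y\in Y$ we have $t_0\xi t_0^{-1}y=\xi y$. Thus $\mathfrak k$ contains $(\operatorname{Ad}t_0-1)\mathfrak g_\ell$. As $t_0$ is not scalar on $H\otimes\Q_\ell$, the ideal $\mathfrak k$ is not contained in $\mathfrak g'\otimes\Q_\ell$. It therefore contains the simple ideal $\mathfrak s\otimes\Q_\ell$. Consequently
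\[M=\Hom_{\mathfrak s}(H_\Q,H'_\Q)\neq0 .\]

The subspace $M\subset\Lambda_\Q$ is stable under $\Gamma$. It is the sum of the simple $\mathbf G$-submodules killed by $\mathfrak s$, so it is a sum of isotypic components. Hence it is a subvariation of Hodge structure.

At each point $w$, evaluation $H_w\otimes M_w\to H'_w\otimes\Q$ is a morphism of Hodge structures. It is injective, since $H_\Q$ is an absolutely simple $\mathfrak s$-module. Both types $(-1,0)$ and $(0,-1)$ occur in $H_w$, and no others occur in $H'_w$. This forces $M_w$ to be of type $(0,0)$.

Choose a nonzero $\mu\in M\cap\Lambda$. As $H$ has rank $2$, the map $\mu$ pulls the polarisation form of $H'$ back to an integer multiple $c_0$ of that of $H$. Transport $\mu$ along a path to $w$. It becomes a nonzero morphism of integral Hodge structures, that is, a nonzero homomorphism $\alpha:\cE_w\to\cA_w$. The polarisation forms are flat, so $\alpha^\vee\alpha=c_0$. In particular $c_0>0$.
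\end{proof}

\subsection{Elliptic factors in a family}

\begin{proposition}\label{family}
Assume {\rm(H)}. Let $U$ be any quasi-projective $K$-scheme with an elliptic curve $\cE$, of invariant $j$, and a principally polarised abelian scheme $\cA$. Let $(w_i)$ be a sequence in $U(K)$ such that
\[h(j(w_i))\to\infty,\qquad h(w_i)\ll h(j(w_i)),\qquad\Hom_K(\cE_{w_i},\cA_{w_i})\neq0 .\]
Then there is $c_0\geq1$ such that, for infinitely many $i$, some $\bar K$-homomorphism $\alpha:\cE_{w_i}\to\cA_{w_i}$ satisfies $\alpha^\vee\alpha=c_0$.
\end{proposition}

\begin{proof}
Replace $U$ by a minimal reduced closed subscheme containing infinitely many terms of the sequence, and keep only those terms. Then $U$ is irreducible and \emph{every proper closed subset contains only finitely many terms}. As $U(K)$ is dense, $U$ is geometrically irreducible. The function $j$ is not constant. After shrinking $U$, we may suppose that it is smooth and that $j$ omits $0$ and $1728$.

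By (H), the hypotheses of Lemma \ref{select} hold for large $i$. We take the subsequence, the extension of $K$ and the data $W,L,D_0,e,\eta$ which it provides. Let $\delta$ be the corresponding constant of Lemma \ref{cover}.

\emph{The tower.} Choose $\alpha_i\in\Hom_K(\cE_{w_i},\cA_{w_i})$ not divisible by $\ell$, so that $\alpha_i$ does not vanish on $\cE_{w_i}[\ell]$. For each $r\geq1$ it defines a $K$-point $w_{i,r}$, lying over $w_i$, of the finite \'etale $U$-scheme
\[\underline{\Hom}(\cE[\ell^r],\cA[\ell^r]).\]
By a diagonal argument we may suppose that, for each $r$, the points $w_{i,r}$ with $i\geq r$ lie on one connected component $U_r$. This component has a $K$-point, so it is geometrically connected. Its fibre is a $G$-orbit $X_r\subset\Lambda/\ell^r\Lambda$. These orbits are compatible with reduction, and $0\notin X_1$. Choose $\varphi\in\varprojlim X_r$. It is a nonzero element of $\Lambda\otimes\Z_\ell$.

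\emph{Fixed points.} Let $t\in\Gamma$ be the image of $u^e$, and let $\delta_r$ be the proportion of points of $X_r$ fixed by $t$. Suppose $\delta_r<\delta$ for some $r$. The exceptional set of Lemma \ref{cover} for $U_r$ projects to a proper closed subset of $U$, so it contains only finitely many of the $w_{i,r}$. For large $i$ we then get
\[2\eta\,h_L(w_i)\leq\lambda(T(w_i))\leq\eta\,h_L(w_i)+O(1).\]
This is impossible, since $h_L(w_i)\to\infty$. Thus $\delta_r\geq\delta$ for every $r$.

Now $\delta_r$ is the measure of $\{g\in G:\ tg\varphi\equiv g\varphi\bmod\ell^r\}$. These sets decrease to the set $Z$ of Lemma \ref{mono}, which therefore has measure at least $\delta$. By Lemma \ref{select}(2), $t$ does not act on $H$ by $\pm1$. We conclude by Lemma \ref{mono}, since complex homomorphisms between abelian varieties over $K$ are defined over $\bar K$.
\end{proof}

\subsection{A uniform bound}

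\begin{definition}
Let $E$ be an elliptic curve without complex multiplication which is an isogeny factor of $A$ over $\bar K$. The composites $E\to A\to E$ of $\bar K$-homomorphisms generate a nonzero ideal of $\End_{\bar K}(E)=\Z$. We denote its positive generator by $\iota(E,A)$.
\end{definition}

\begin{theorem}\label{uniform}
Assume {\rm(H)}, and fix $g\geq1$ and $c>0$. Then $\iota(E,A)$ is bounded on the set of pairs $(E,A)$ over $K$ such that $E$ has no complex multiplication, $\dim A=g$, and
\[\Hom_K(E,A)\neq0,\qquad\max(h_F(A),\n(A))\leq c\,\big(h(j(E))+1\big).\]
\end{theorem}

\begin{proof}
By duality $\iota(E,A^\vee)=\iota(E,A)$, and hence $\iota(E,(A\times A^\vee)^4)=\iota(E,A)$. After changing $g$ and $c$, we may therefore suppose that $A$ is principally polarised.

Let $(E_i,A_i)$ be a sequence of such pairs with $\iota(E_i,A_i)\to\infty$. A bound for $h(j(E_i))$ would bound $\n(A_i)$ and leave finitely many pairs up to $\bar K$-isomorphism. So $h(j(E_i))\to\infty$.

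The bad places of $E_i$ are bad for $A_i$. Lemma \ref{param} thus represents $(E_i,A_i)$ by a point $w_i\in U_g(K)$ with $h(w_i)\ll h(j(E_i))$ for large $i$. By Proposition \ref{family}, $\iota(E_i,A_i)$ divides a fixed positive integer for infinitely many $i$. This is a contradiction.
\end{proof}

\section{Proof of Theorem 1.1}

Every elliptic curve with invariant $j\neq0,1728$ is a quadratic twist of
\[E_j:\quad y^2+xy=x^3-\frac{36}{j-1728}\,x-\frac1{j-1728}.\]
This equation has discriminant $j^2/(j-1728)^3$, so
\begin{equation}\label{twist}
\n(E_j)\leq3h(j)+O(1).
\end{equation}

\subsection{The abelian surface attached to a congruence}

Let $\psi:E[N]\to E'[N]$ be a congruence. Its graph is defined over $K$, and so is the isogeny of degree $N^2$
\[q:E\times E'\longrightarrow A_\psi=(E\times E')/\{(x,\psi x):x\in E[N]\}.\]

\begin{lemma}\label{glue}
Let $F$ be $K$ or $\bar K$, and let $\alpha:E\to A_\psi$ and $\beta:A_\psi\to E$ be homomorphisms over $F$. There are $a,b\in\End_F(E)$, $a'\in\Hom_F(E,E')$ and $b'\in\Hom_F(E',E)$ such that $N\beta\alpha=ba+b'a'$ and
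\begin{equation}\label{cong}
a'=\psi a,\qquad b+b'\psi=0\qquad\text{on }E[N].
\end{equation}
\end{lemma}

\begin{proof}
Let $q':A_\psi\to E\times E'$ be the isogeny with $qq'=N$. Put $(a,a')=q'\alpha$ and $(b,b')=\beta q$. Their composite is $N\beta\alpha$. The map $q\circ(a,a')=N\alpha$ kills $E[N]$, so $(a,a')$ sends $E[N]$ into the graph of $\psi$. The map $(b,b')$ kills this graph.
\end{proof}

\subsection{Bounding the level}

Suppose that $E$ and $E'$ are $N$-congruent, with $N\geq3$, and are not isogenous over $K$. Let $j$ and $j'$ be their invariants. By symmetry we may assume $h(j')\leq h(j)$.

We first bound $N$ in terms of $h(j)$. Take a $K$-isogeny $f:E\times E'\to A_\psi$ as in \eqref{MW}, and a $K$-isogeny $f'$ with $f'f=\deg f$. Restricting $f$ to $E$ and projecting $f'$ to $E$ gives $K$-homomorphisms with $\beta\alpha=\deg f$. Apply Lemma \ref{glue} with $F=K$. We have $a'=b'=0$, so $a$ and $b$ are divisible by $N$. Hence $N$ divides $\deg f$, and
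\begin{equation}\label{logN}
N\ll(h(j)+1)^\gamma .
\end{equation}
The field $K$ contains only finitely many invariants of curves with complex multiplication. So \eqref{logN} settles the case where $E$ has complex multiplication, and we now exclude it.

Twisting both curves by the same quadratic character, we may suppose $E=E_j$. Let $v\nmid N$ be a place where $E$ has good reduction and $v(j')\geq0$. Then $E'$ has potentially good reduction at $v$ and $E'[N]$ is unramified. Since $N\geq3$, the curve $E'$ has good reduction at $v$ \cite{ST}. Therefore
\[\n(A_\psi)\leq\n(E)+h(j')+\log N,\qquad h_F(A_\psi)\leq h_F(E)+h_F(E')+\log N .\]
By \eqref{twist} and \eqref{logN}, both quantities are $\ll h(j)+1$. Theorem \ref{uniform} shows that $\iota(E,A_\psi)$ is bounded in terms of $K$.

Finally apply Lemma \ref{glue} with $F=\bar K$ and arbitrary $\alpha,\beta$. Here $a$ and $b$ are integers. The group $\Hom_{\bar K}(E,E')$ has rank at most one and no nonzero Galois invariant. So some $\sigma\in G_K$ sends $(a',b')$ to $(-a',-b')$. Conjugating \eqref{cong} by $\sigma$, which commutes with $\psi$, shows that $2a$, $2b$, $2a'$ and $2b'$ kill the $N$-torsion. They are thus divisible by $N$, and
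\[4N\beta\alpha=(2b)(2a)+(2b')(2a')\in N^2\Z .\]
Hence $N$ divides $4\,\iota(E,A_\psi)$. This proves Theorem \ref{T1}.\qed

\section{Proof of Theorem 1.2}

Let $E$ be an elliptic curve over $K$ without complex multiplication. For every $A$ which is $K$-isogenous to $E$ or to $E^2$, the estimate \eqref{MW} gives $h_F(A)\ll h(j(E))+1$. Moreover $\n(A)=\n(E)$. From \eqref{twist} and Theorem \ref{uniform} we obtain the following statement.

\begin{lemma}\label{powers}
If $E=E_j$, then $\iota(E,A)$ is bounded in terms of $K$ alone for all such $A$.
\end{lemma}

Let $E\to E'$ be a cyclic $K$-isogeny of degree $N$. Its kernel remains Galois stable after a quadratic twist, so we may suppose $E=E_j$. The isogeny and its dual generate $\Hom_{\bar K}(E,E')$ and $\Hom_{\bar K}(E',E)$. Hence $\iota(E,E')=N$, and Lemma \ref{powers} proves (1).

For (2), take $p$ large enough that the determinant of $\rho_{E,p}$ is onto $\F_p^*$; this depends only on $K$. Suppose $\rho_{E,p}$ is not surjective. By \cite{Se1}, \S2, its image lies in a Borel subgroup, or lies in the normaliser of a Cartan subgroup, or has projective image $A_4$, $S_4$ or $A_5$.

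In the first case $p$ is bounded by (1). In the third it is bounded in terms of $[K:\Q]$, by Serre's description of inertia at $p$ (see \cite{Ma1}, Introduction).

In the second case, choose an element $\psi$ of trace zero in the Cartan subgroup. It is not scalar, and
\[\sigma\psi\sigma^{-1}=\chi(\sigma)\psi\qquad(\sigma\in G_K)\]
for a character $\chi:G_K\to\{\pm1\}$. This relation is unchanged by a quadratic twist, so again we may suppose $E=E_j$.

If $\chi\neq1$, then $\psi$ is a $p$-congruence between $E$ and its twist by $\chi$. These curves are not $K$-isogenous, because $\End_{\bar K}(E)=\Z$. So Theorem \ref{T1} bounds $p$.

If $\chi=1$, apply Lemma \ref{glue} with $E'=E$, $N=p$ and $F=\bar K$. The maps $a,a',b,b'$ are integers. Since $\psi$ is not scalar, \eqref{cong} makes all four divisible by $p$. Thus $p$ divides $\iota(E,A_\psi)$, and Lemma \ref{powers} bounds $p$. This proves Theorem \ref{T2}.\qed

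\section{Diagonal quotient surfaces and Kummer surfaces}

The bound in Theorem \ref{T1} must depend on $K$, since any algebraic point of $Z_{N,\varepsilon}$ is rational over some number field. For non-density of rational points, however, the bound is absolute. This gives the weak Bombieri--Lang conjecture for all but finitely many of these surfaces, under $abc$.

\begin{theorem}
There is an absolute constant $N_0$ such that $Z_{N,\varepsilon}(K)$ is not Zariski dense, for every $N\geq N_0$, every $\varepsilon\in(\Z/N\Z)^*$ and every number field $K$ satisfying the $abc$ conjecture.
\end{theorem}

\begin{proof}
Let $U=(\PP^1\setminus\{0,1728,\infty\})^2$, with coordinates $(j,j')$ and height $h(j)+h(j')$. Over $U$, the surface $Z_{N,\varepsilon}$ is the finite \'etale cover classifying the isomorphisms $E_j[N]\to E_{j'}[N]$ of determinant $\varepsilon$, up to sign. It is geometrically connected, and its fibre is a torsor under $P_N=\SL_2(\Z/N\Z)/\pm1$.

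A loop with monodromy $(t,t')$ acts on this fibre by $\psi\mapsto t'\psi t^{-1}$. Its fixed points, if there are any, form a coset of the centraliser of $t$. Their proportion is thus at most $1/c_N(t)$, where $c_N(t)$ is the size of the conjugacy class of $t$ in $P_N$. For a fixed $t\in\SL_2(\Z)\setminus\{\pm1\}$ we have $c_N(t)\to\infty$ with $N$, since $t$ has infinitely many conjugates in $\SL_2(\Z)/\pm1$.

Take the finite list of Remark \ref{list} for $\kappa=1/30$. Each member gives a matrix $t\neq\pm1$ by Lemma \ref{select}(2), and a constant $\delta$ by Lemma \ref{cover}. Choose $N_0$ such that $c_N(t)>1/\delta$ for every member and every $N\geq N_0$.

Suppose $Z_{N,\varepsilon}(K)$ is dense for some $N\geq N_0$. There are countably many proper closed subsets defined over $K$, so we can choose a sequence of $K$-points meeting each of them finitely often. Exchanging the two factors if necessary, we may suppose that $h(j'_i)\leq h(j_i)$ along a subsequence. Then $h(j_i)\to\infty$, and Lemma \ref{abc} gives $m(j_i)\geq\kappa\,(h(j_i)+h(j'_i))$ for large $i$. Lemma \ref{select}(1) now contradicts Lemma \ref{cover}.
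\end{proof}

V\'arilly-Alvarado and Viray \cite{VV} related uniform bounds for Brauer groups of Kummer surfaces to the Galois action on torsion points of elliptic curves. Our two theorems give such a bound in Picard number $18$.

\begin{corollary}
Let $K$ satisfy the $abc$ conjecture. Let $E$ and $E'$ be elliptic curves over $K$ which are not isogenous over $\bar K$, and suppose $E$ has no complex multiplication. If $X$ is the Kummer surface of $E\times E'$, the order of $\Br(X_{\bar K})^{G_K}$ is bounded in terms of $K$ alone.
\end{corollary}

\begin{proof}
By Skorobogatov and Zarhin (\cite{SZ}, \S\S1 and 3), there are Galois isomorphisms $\Br(X_{\bar K})[n]\simeq\Hom(E[n],E'[n])$. An invariant element of order $n$ thus gives an equivariant map $\psi:E[n]\to E'[n]$. For some $n'\mid n$, its image is isomorphic to $\Z/n\times\Z/n'$ and its kernel is cyclic of order $n/n'$.

Put $E_1=E/\ker\psi$. The subgroup $E[n]/\ker\psi$ of $E_1$ contains $E_1[n']$, which $\psi$ maps isomorphically onto $E'[n']$. Let $B$ be a constant valid in both Theorems \ref{T1} and \ref{T2}. They give $n'\leq B$ and $n/n'\leq B$. So $\Br(X_{\bar K})^{G_K}$ is a subgroup of $(\Q/\Z)^4$ whose elements have order at most $B^2$. Its order is at most $B^8$.
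\end{proof}

\begin{thebibliography}{MW2}

\bibitem[AV]{AV} D. Abramovich, A. V\'arilly-Alvarado, \emph{Level structures on abelian varieties and Vojta's conjecture}, Compositio Math. 153 (2017), 373--394.

\bibitem[BT]{BT} B. Bakker, J. Tsimerman, \emph{$p$-torsion monodromy representations of elliptic curves over geometric function fields}, Ann. of Math. 184 (2016), 709--744.

\bibitem[BB]{BB} M. Bhargava, A. Burungale, \emph{Hilbert's tenth problem over number fields}, arXiv:2612.08971.

\bibitem[BP]{BP} Yu. Bilu, P. Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. 173 (2011), 569--584.

\bibitem[BG]{BG} E. Bombieri, W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem[CT]{CT} A. Cadoret, A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, I}, Duke Math. J. 161 (2012), 2605--2634.

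\bibitem[CF]{CF} J. Cremona, N. Freitas, \emph{Global methods for the symplectic type of congruences between elliptic curves}, Rev. Mat. Iberoam. 38 (2022), 1--32.

\bibitem[Da]{Da} H. Darmon, \emph{Serre's conjectures}, in Seminar on Fermat's Last Theorem, CMS Conf. Proc. 17 (1995), 135--153.

\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem[El]{El} N. Elkies, \emph{$ABC$ implies Mordell}, Internat. Math. Res. Notices (1991), no. 7, 99--109.

\bibitem[Fa]{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983), 349--366.

\bibitem[Fr]{Fr} G. Frey, \emph{Links between solutions of $A-B=C$ and elliptic curves}, in Number Theory (Ulm, 1987), Lecture Notes in Math. 1380 (1989), 31--62.

\bibitem[FK]{FK} G. Frey, E. Kani, \emph{Curves of genus $2$ covering elliptic curves and an arithmetical application}, in Arithmetic Algebraic Geometry, Progr. Math. 89 (1991), 153--176.

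\bibitem[GR]{GR} \'E. Gaudron, G. R\'emond, \emph{Polarisations et isog\'enies}, Duke Math. J. 163 (2014), 2057--2108.

\bibitem[KS]{KS} E. Kani, W. Schanz, \emph{Modular diagonal quotient surfaces}, Math. Z. 227 (1998), 337--366.

\bibitem[KO]{KO} A. Kraus, J. Oesterl\'e, \emph{Sur une question de B. Mazur}, Math. Ann. 293 (1992), 259--275.

\bibitem[LV]{LV} E. Larson, D. Vaintrob, \emph{Determinants of subquotients of Galois representations associated with abelian varieties}, J. Inst. Math. Jussieu 13 (2014), 517--559.

\bibitem[MW1]{MW1} D. Masser, G. W\"ustholz, \emph{Galois properties of division fields of elliptic curves}, Bull. London Math. Soc. 25 (1993), 247--254.

\bibitem[MW2]{MW2} D. Masser, G. W\"ustholz, \emph{Factorization estimates for abelian varieties}, Publ. Math. IH\'ES 81 (1995), 5--24.

\bibitem[Ma1]{Ma1} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977), 33--186.

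\bibitem[Ma2]{Ma2} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978), 129--162.

\bibitem[Ra]{Ra} M. Raynaud, \emph{Hauteurs et isog\'enies}, Ast\'erisque 127 (1985), 199--234.

\bibitem[Se1]{Se1} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972), 259--331.

\bibitem[Se2]{Se2} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES 54 (1981), 123--201.

\bibitem[ST]{ST} J.-P. Serre, J. Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. 88 (1968), 492--517.

\bibitem[SZ]{SZ} A. Skorobogatov, Yu. Zarhin, \emph{The Brauer group of Kummer surfaces and torsion of elliptic curves}, J. reine angew. Math. 666 (2012), 115--140.

\bibitem[VV]{VV} A. V\'arilly-Alvarado, B. Viray, \emph{Abelian $n$-division fields of elliptic curves and Brauer groups of product Kummer and abelian surfaces}, Forum Math. Sigma 5 (2017), e26.

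\bibitem[Za]{Za} Yu. Zarhin, \emph{A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction}, Invent. Math. 79 (1985), 309--321.

\end{thebibliography}
\end{document}
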